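# Tight sample complexity for learning the components of a Gaussian mixture in total variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mixtures of Gaussians with unknown and unequal covariance matrices are a standard model for heterogeneous data. The number of observations needed to recover their components in total variation has been known only up to polynomial factors, even for two components. We show that for every fixed number $k\ge2$ of components it is
$$\frac{d^2}{\varepsilon^4}+\frac1{\varepsilon^{8k-4}}$$
up to logarithmic factors, where $d$ is the dimension and $\varepsilon$ the accuracy. The weights are bounded away from zero, but nothing is assumed about the means, the condition numbers or the separation of the components. For components within a bounded distance of the standard normal distribution we determine the rate up to constants, without any condition on the weights. The proofs are based on zero counts in Tchebycheff systems. The main new tool is an inequality that combines two families of moments known to different accuracies.

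## 1. Introduction

The estimation of Gaussian mixtures goes back to Pearson (1894), who fitted two normal components by the method of moments. In many applications the components themselves are of interest, because each describes a subpopulation. Consider, for example, a trial in which many correlated outcomes are recorded for patients of several unobserved types. The types may differ in their mean outcomes and in their correlation structure. A natural requirement, which does not depend on the units of measurement, is to estimate the distribution of each type to within $\varepsilon$ in total variation.

Kalai, Moitra and Valiant (2010) and Moitra and Valiant (2010) proved that polynomially many observations suffice for this task [see also Belkin and Sinha (2010)]. Hardt and Price (2015) treated two components. They found the exact order $\varepsilon^{-12}$ on the real line and proved the lower bound $\varepsilon^{-(6k-2)}$ for $k$ components. For total variation in dimension $d$ their bound is $d^{30}\varepsilon^{-36}$, or $d^6\varepsilon^{-12}$ if the two covariance matrices are comparable, up to logarithms. The mixture density can be learned from about $d^2/\varepsilon^2$ observations [see Ashtiani et al. (2020)]. Together with the identifiability results of Liu and Moitra (2021) and Bakshi et al. (2022), this leads to bounds of the form $d^2\varepsilon^{-C(k)}$ for the components, with exponents that are not claimed to be sharp.

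Sharp rates are available in smaller models. For location mixtures on the line they were found by Heinrich and Kahn (2018) and Wu and Yang (2020). Doss et al. (2023) obtained the rate $(d/n)^{1/4}+n^{-1/(4k-2)}$ for a known covariance matrix, and Bui (2026) the rate $(d/n)^{1/(4k)}$ for a common unknown one. Pointwise rates for unequal covariances were studied by Ho and Nguyen (2016) and Zhang and Zhang (2026). The closest result is that of Zhang (2026), who proved that the minimax rate for unequal covariances is $n^{-1/(8k-4)}$ when the dimension is fixed and the parameter set is compact. As far as we know, the joint dependence on $d$ and $\varepsilon$ for the total variation loss has not been determined for any $k\geq 2$.

In the present paper we solve this problem. The starting point is an idea from optimal design. Dette et al. (2016) reduce a model with several outcomes to one block of linearly independent functions of a scalar variable. They then use the Tchebycheff property of these functions to bound the number of atoms needed to reproduce given moments. We use the same kind of count in the opposite direction: a signed measure with few atoms cannot have many vanishing moments. Most of the work consists in reducing a $d$-dimensional mixture to such blocks without losing powers of $d$.

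Section 2 contains the model and three results on sums of exponentials. Section 3 treats components within a bounded distance of the standard normal distribution, and Section 4 extends the result to arbitrary Gaussians. Examples are given in Section 5 and open questions in Section 6. All proofs are in Section 7.

## 2. Gaussian mixtures and Tchebycheff systems

We observe independent vectors $X_1,\dots,X_n\in\mathbb R^d$ with distribution
$$P_G=\sum_j p_j\,\mathcal N(\mu_j,\Sigma_j),$$
where the mixing distribution $G=\sum_jp_j\delta_{(\mu_j,\Sigma_j)}$ has at most $k\ge2$ atoms. The Wasserstein distance between two mixing distributions is the smallest expected distance under a coupling. We write $W$ if the distance between atoms is $|\mu-\mu'|+\|\Sigma-\Sigma'\|_F$, and $W_{\rm TV}$ if it is the total variation distance between the two Gaussians.

The operator norm is denoted by $\|\cdot\|$ and the orthogonal projection onto a subspace $Y$ by $P_Y$. We put $A|_Y=P_YAP_Y$. The constants $c$, $C$ and those implied by $\lesssim$ depend only on $k$ and on quantities declared to be fixed. They never depend on $d$ or $n$.

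We parametrize a component by $\theta=(\mu,A)$ with $A=\Sigma-I$, and define
$$q_\theta(z)=\mu^Tz+\tfrac12z^TAz,\qquad F_G(z)=\int e^{q_\theta(z)}\,dG(\theta),\qquad z\in\mathbb C^d .$$
For a real polynomial $P$ let $\langle P,F\rangle=(P(\partial)F)(0)$ and $\|P\|_*^2=\langle P,P\rangle$. Multiplication by $P$ is adjoint to $P(\partial)$, and restriction to a subspace does not increase $\|\cdot\|_*$. For bounded degrees, $\|PQ\|_*\lesssim\|P\|_*\|Q\|_*$. The Hermite polynomial $h_P(x)=\langle P,e^{z^Tx-z^Tz/2}\rangle$ satisfies
$$E\,h_P(X_1)=\langle P,F_G\rangle. \tag{2.1}$$

A set of $s+1$ smooth functions is an extended Tchebycheff system if each nontrivial linear combination has at most $s$ real zeros, counted with multiplicity [see Karlin and Studden (1966)]. Distinct exponentials $e^{y_0x},\dots,e^{y_sx}$ form such a system. This gives the following result, which for constant $P_c$ is the zero count of Kalai, Moitra and Valiant (2010).

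**Theorem 2.1.** *Let $q_c(t)=a_ct+b_ct^2/2$, $c=1,\dots,J$, be distinct real polynomials with $b_1=\max_cb_c$. Let $P_c$ be nonzero real polynomials of degrees $d_c$. Then $\sum_cP_ce^{q_c}$ vanishes at $0$ to order at most*
$$d_1+\sum_{c\ge2}\big(2\lfloor d_c/2\rfloor+2\big)\le\sum_c(d_c+2)-2 .$$

An *exponent* is a real polynomial of degree at most two without constant term. The distance between two exponents is the norm of the difference of their linear parts plus the square root of the norm of the difference of their quadratic parts. With a sum $F=\sum_{j=1}^Nc_je^{q_j}$, $c_j\in\mathbb R$, we associate the signed measure $\Delta=\sum_jc_j\delta_{q_j}$ and the norm
$$\|\Delta\|_{BL}=\sup\Big\{\int f\,d\Delta:\ |f|\le1,\ f\text{ is 1-Lipschitz}\Big\}.$$
Let $|F|_m$ be the largest modulus of a Taylor coefficient of $F$ of total degree at most $m$. In the next two theorems we fix $N$, the number of variables, and a bound $R$ on the coefficients of the exponents.

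**Theorem 2.2.**

*(a) On every fixed complex ball, $|F|\lesssim|F|_{2N-2}$.*

*(b) The same bound holds for each partial sum whose exponents are at distance at least $\eta$ from the remaining ones, where $\eta>0$ is fixed.*

*(c) If $N\ge2$ and $\sum_j|c_j|\le R$, then $\|\Delta\|_{BL}\lesssim|F|_{2N-2}^{1/(2N-2)}$.*

For $N=2k$, part (c) gives the exponent $4k-2$ in the rate of Zhang (2026), and we claim no novelty for it. Its proof follows the grouping of atoms by scale in Heinrich and Kahn (2018). The next result is the main new tool.

**Theorem 2.3.** *Let $F(t,s)=\sum_{j=1}^Nc_je^{q_j(t)+b_js}$, where $t,s$ are scalar variables and $\sum_j|c_j|\le R$. Define*
$$\delta(F)=|F|_{N-1}+|F(\cdot,0)|_{2N-2}^{1/2}.$$

*(a) For every fixed $m$, $|F|_m\lesssim\delta(F)$.*

*(b) If $N\ge2$, then $\|\Delta\|_{BL}\lesssim\delta(F)^{1/(N-1)}$.*

**Remark 2.1.** To conclude $\|\Delta\|_{BL}\lesssim\varepsilon$ from Theorem 2.2, all moments must be known with accuracy $\varepsilon^{2N-2}$. In Theorem 2.3 this accuracy is required only for the moments that do not involve $b_j$. For the others its square root is enough.

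## 3. Optimal rates for components in a bounded set

Throughout, let
$$\varepsilon_n=\Big(\frac{d^2}n\Big)^{1/4}+n^{-1/(8k-4)},\qquad r=\lceil n^{1/4}\rceil .$$

### 3.1 Bounds on the distance between mixing distributions

As in Doss et al. (2023), a preliminary estimate $G_0$ is used to select a small set of moments, which are then estimated from new data. For location mixtures one can simply project the data. Here this is not possible, because no projection isolates the quantities $\operatorname{tr}(BA_j)$. The second moment of $X^TBX$, for instance, also involves $\operatorname{tr}(BA_jBA_j)$.

We therefore split $B$ into a part of rank $r$ and a remainder of small operator norm. The first part causes a stochastic error of order $r/\sqrt n$ and the second a bias of order $1/r$. Both are of order $n^{-1/4}$, which is exactly the accuracy required by Theorem 2.3.

Let $M=M(k)$ be a large constant. For a subspace $Y$, let $\mathcal P(Y)$ be the set of all polynomials of degree at most $M$ in $M$ arbitrary linear forms and $M$ arbitrary quadratic forms of $P_Yz$. Given subspaces $U,V\subset\mathbb R^d$ and a space $\mathcal B$ of symmetric matrices, we define five classes. In each of them $Y$ ranges over all subspaces of the stated dimension.

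| Class | Polynomials | $\pi_i$ |
|---|---|---|
| $\mathcal T_1$ | $Q\in\mathcal P(Y)$, $\dim Y\le3$ | $d$ |
| $\mathcal T_2$ | $(z^TBz)^2$, $B$ symmetric | $d^2$ |
| $\mathcal T_3$ | $Q\in\mathcal P(U)$ | $1$ |
| $\mathcal T_4$ | $(z^TBz)^aQ$, $B\in\mathcal B$, $0\le a\le M$, $Q\in\mathcal P(U+V+Y)$, $\dim Y\le M\varepsilon_n^{-2}$ | $\sqrt n$ |
| $\mathcal T_5$ | $(z^TBz)^aQ$, $B\in\mathcal B$, $0\le a\le M$, $Q\in\mathcal P(Y)$, $\dim Y\le Mr$ | $rd$ |

For a number $K\ge1$, we say that $H$ and $H'$ *agree on* $\mathcal T_i$ if
$$|\langle P,F_H-F_{H'}\rangle|\le K\sqrt{\pi_i/n}\,\|P\|_*\qquad\text{for all }P\in\mathcal T_i .$$

**Theorem 3.1.** *Assume $\varepsilon_n\le1$, and consider probability measures with at most $k$ atoms in $\{|\mu|\le1,\ \|A\|_F\le1\}$. For each such $G_0$ there exist $U,V,\mathcal B$, with $\dim U\lesssim1$, $\dim V\le kr$ and $\dim\mathcal B\le k$, that have the following property. If $G$ and $G'$ both agree with $G_0$ on $\mathcal T_1,\mathcal T_2$, and agree with each other on $\mathcal T_3,\mathcal T_4,\mathcal T_5$, then*
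$$W(G,G')\lesssim K\varepsilon_n .$$

### 3.2 Minimax rates

Let $\mathcal G_k(R)$ be the set of mixing distributions with at most $k$ atoms, all of which satisfy $|\mu|\le R$, $\|\Sigma-I\|_F\le R$ and $\Sigma\succeq0$. The weights are arbitrary.

**Theorem 3.2.**

*(a) Fix $\alpha\in(0,1)$. For every $R\ge1$ there is an estimator $\hat G\in\mathcal G_k(R)$ such that, for all $G\in\mathcal G_k(R)$,*
$$W(\hat G,G)\le CR^C\varepsilon_n$$
*with probability at least $1-\alpha$.*

*(b) For every estimator there is a $G\in\mathcal G_k(1)$ such that $W(\hat G,G)\ge c\min(\varepsilon_n,1)$ with probability greater than $1/3$. The same holds for $W_{\rm TV}$. The distribution $G$ can be taken with nonsingular components and with all weights at least $w_k$, where $w_k>0$ depends only on $k$.*

## 4. Mixtures of arbitrary Gaussians

We now remove all bounds on the parameters. Let $\mathcal G_{k,w}$ be the set of mixing distributions with at most $k$ nonsingular Gaussian components and all weights at least $w$. Let $n^*(\varepsilon)$ be the smallest sample size for which some estimator satisfies $W_{\rm TV}(\hat G,G)\le\varepsilon$ with probability at least $2/3$, for every $G\in\mathcal G_{k,w}$.

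**Theorem 4.1.** *Fix $k\ge2$ and $0<w\le w_k$. For all $d\ge1$ and $0<\varepsilon\le c$,*
$$c\Big(\frac{d^2}{\varepsilon^4}+\frac1{\varepsilon^{8k-4}}\Big)\le n^*(\varepsilon)\le C\Big(\frac{d^2}{\varepsilon^4}+\frac1{\varepsilon^{8k-4}}\Big)\log^C\frac d\varepsilon .$$
*The upper bound holds for every fixed $w>0$ and is attained by an estimator with values in $\mathcal G_{k,w}$.*

The proof reduces the problem to Theorem 3.2 by rejection sampling. Up to a negligible error, the accepted observations again form a Gaussian mixture with at most $k$ components, now with $R$ equal to a power of $\log n$.

## 5. Examples

**Example 5.1.** Let $k=2$ and $W_{\rm TV}(\hat G,G)\le w\varepsilon$. Every component of either mixture is then within $\varepsilon$ of a component of the other, so that the components can be paired. This is the criterion of Hardt and Price (2015). Their bound $d^{30}\varepsilon^{-36}$ is therefore replaced by
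$$d^2\varepsilon^{-4}+\varepsilon^{-12},$$
up to logarithms, although their estimator is computationally efficient and ours is not. The mixtures used for Theorem 3.2(b) have separated supports, so the lower bound also applies to this criterion. For general $k$ the same pairing exists if the $k$ true components are more than $2\varepsilon$ apart.

**Example 5.2.** The two terms of $\varepsilon_n$ are equal at $d=n^{(k-1)/(2k-1)}$. Below this threshold, estimation in $\mathcal G_k(1)$ is as accurate as on the real line, up to constants. For three components the error is of order $n^{-1/20}$ as long as $d\le n^{2/5}$, and of order $(d^2/n)^{1/4}$ for $n^{2/5}\le d\le n^{1/2}$.

## 6. Conclusions and further research

We have determined the sample complexity of learning the components of a Gaussian mixture in total variation, up to logarithmic factors. The cost of the dimension and the cost of the number of components turn out to be additive. The factor $d^2$ multiplies only $\varepsilon^{-4}$, however large $k$ is.

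Several questions remain. We do not know whether the logarithms and the lower bound on the weights can be removed from Theorem 4.1, as they can for parameters in a bounded set. The constants come from compactness arguments and are not explicit in $k$. Finally, the estimator requires an exhaustive search, and it would be interesting to know which sample sizes can be achieved in polynomial time.

## 7. Appendix

### 7.1 Proof of Theorem 2.1

Multiplication by $e^{bt^2/2}$ does not change the order of vanishing, so we may assume that all $b_c>0$. The function in question equals $\int e^{tx}f(x)\,dx$ with $f=\sum_cP_c(-\partial)\varphi_{a_c,b_c}$, where $\varphi_{a,b}$ is the density of $\mathcal N(a,b)$. Put $e_c=2\lfloor d_c/2\rfloor+2$.

It suffices to show that $f$ has at most $d_1+\sum_{c\ge2}e_c$ distinct real zeros. Indeed, a polynomial $Q$ of at most this degree then satisfies $\int Qf>0$, so one of the corresponding moments of $f$ is nonzero.

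We use induction on the number of distinct $b_c$. If there is only one, $f/\varphi_{0,b_1}$ is an exponential polynomial, which has at most $\sum_c(d_c+1)-1$ zeros. Otherwise let $b=\min_c b_c$ and $S=\{c:b_c=b\}$. Then $f=\varphi_{0,b}*T$ with
$$T=g+\sum_{c\in S}P_c(-\partial)\delta_{a_c},\qquad g=\sum_{c\notin S}P_c(-\partial)\varphi_{a_c,b_c-b}.$$
Let $Q$ be the product of $\prod_{c\in S}(x-a_c)^{e_c}$ and of one linear factor for each sign change of $g$. Then $Qg$ has constant sign. By the induction hypothesis, $s=\deg Q$ does not exceed the asserted bound.

Suppose that $f$ has distinct zeros $y_0,\dots,y_s$. Then $T$ annihilates the functions $\varphi_{y_i,b}$, which form an extended Tchebycheff system. Their span contains a function $h\ne0$ that vanishes at the $s$ zeros of $Q$, with multiplicities, and hence has no further zeros. Thus $h/Q$ has constant sign. Since $e_c>d_c$, we obtain $T(h)=\int gh\neq0$, a contradiction. $\square$

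### 7.2 Proof of Theorem 2.2

Multiplication by $e^{\pm q_1}$ changes $|F|_m$ by a bounded factor. If the exponents have diameter at most $\tau\le1$, we can write
$$F(z)=e^{q_1(z)}H(\tau z),\tag{7.1}$$
where the exponents of $H$ have diameter at most one. Then $|H|_m\lesssim\tau^{-m}|F|_m$. Subtracting $f(q_1)$ from a test function $f$ also shows that
$$\|\Delta\|_{BL}\le|F(0)|+\tau\|\Delta_H\|_{BL}.\tag{7.2}$$

Suppose that $H$ satisfies (a). By Cauchy's estimates, on any fixed ball $H(\tau z)$ differs from its Taylor polynomial of degree $2N-2$ by
$$O(\tau^{2N-1}|H|_{2N-2})=O(\tau|F|_{2N-2}).$$
This has two consequences. First, it is enough to prove (a) for diameter at least one. Second, once (a) is known for $N$ terms, we have the following property.

**(C)** If all exponents of a sequence $F^\nu$ of sums with $N$ terms converge to $q$, and $|F^\nu|_{2N-2}=O(M_\nu)$, then a subsequence of $F^\nu/M_\nu$ converges locally uniformly to $Pe^q$, where $\deg P\le2N-2$.

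We prove (a) and (b) by induction on $N$, the case $N=1$ being obvious. If one of them fails, there is a violating sequence $F^\nu$ whose exponents converge to at least two distinct limits $q_c$. Group the terms by their limits into sums $F_c^\nu$ with $N_c<N$ terms, and put $M_\nu=\sum_c|F_c^\nu|_{2N_c-2}$.

By (C), along a subsequence $F_c^\nu/M_\nu\to P_ce^{q_c}$, where $\deg P_c\le2N_c-2$ and not all $P_c$ vanish. Restrict the limit to a generic real line. By Theorem 2.1, $\sum_cP_ce^{q_c}$ vanishes to order at most $2N-2$. Hence $M_\nu=O(|F^\nu|_{2N-2})$. Every union of groups therefore satisfies the asserted bound, a contradiction.

For (c), inequality (7.2) reduces the claim to diameter at least one. The exponents then split into two sets at distance at least $1/N$. Apply (b) and the induction hypothesis to each set. For a single term $\|\Delta\|_{BL}=|F|_0$, and the smaller power is permitted because $|F|_{2N-2}$ is bounded. $\square$

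### 7.3 Proof of Theorem 2.3

We use induction on $N$ and, for fixed $N$, on the number of distinct $b_j$. If there is only one, then $F=e^{b_1s}F(t,0)$ and both parts follow from Theorem 2.2.

In (7.1) we have $\delta(H)\lesssim\tau^{1-N}\delta(F)$. If (a) holds for $H$, the coefficients of $H(\tau\,\cdot)$ of degree at least $N$ are therefore $O(\delta(F))$. Together with (7.2), this reduces both parts to the case of diameter at least one.

**(a)** By Theorem 2.2(a) it suffices to bound $|F|_{2N-2}$. Suppose that $M_\nu=|F^\nu|_{2N-2}$ and $\delta(F^\nu)=o(M_\nu)$. Along a subsequence the exponents converge and $F^\nu/M_\nu\to\Phi\neq0$. The limit vanishes to order at least $N$. Moreover $M_\nu$ is bounded, and
$$|F^\nu(\cdot,0)|_{2N-2}=o(M_\nu^2).\tag{7.3}$$
We show that $\Phi$ vanishes to order at most $N-1$.

The induction hypothesis will be used in the following form. If sums with $N'$ terms are covered by it, satisfy (7.3), and converge to $\Psi$ after division by $M_\nu$, then
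$$|\Psi|_m\le C_m|\Psi|_{N'-1}\quad\text{for all }m.\tag{7.4}$$

*Case 1: the $q_j^\nu$ have at least two distinct limits $q_g$.* Group the terms by these limits into sums $F_g^\nu$ with $N_g<N$ terms. Apply Theorem 2.2(b) to $F^\nu$ and to $F^\nu(\cdot,0)$. It shows that each group satisfies (7.3) and that, along a subsequence, $F_g^\nu/M_\nu\to e^{q_g(t)}\Phi_g(t,s)$ with $\Phi_g(t,0)=0$. By (C), the coefficient of each power of $s$ in $\Phi_g$ is a polynomial in $t$.

Let $a\ge1$ be the lowest power of $s$ that occurs in any $\Phi_g$, and let $R_g(t)$ be its coefficient. Within a group the differences of the $q_j^\nu$ tend to zero. Hence (7.4) applies to $\Phi_g(Tt,\sigma s)$ for every $T\ge1$ and $0<\sigma\le1$, with constants independent of $T$ and $\sigma$. Divide by $\sigma^a$, let $\sigma\to0$, and then let $T\to\infty$. This gives
$$\deg R_g+a\le N_g-1\qquad\text{whenever }R_g\ne0 .$$
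The coefficient of $s^a$ in $\Phi$ is $\sum_gR_ge^{q_g}$. By Theorem 2.1 it vanishes to order at most
$$\sum_{R_g\ne0}(N_g+1-a)-2\le N-1-a .$$
This is the required bound.

*Case 2: the $q_j^\nu$ have a common limit.* After multiplication by $e^{-q_1^\nu}$ we may take this limit to be zero. The $b_j^\nu$ then have at least two limits $\beta_i$, and we group the terms accordingly. By Theorem 2.2(b) and (C), along a subsequence $F_i^\nu/M_\nu\to e^{\beta_is}P_i(t,s)$ with polynomials $P_i$. Applying (C) to $F_i^\nu(t,s^2)$ shows that $P_i(t,s^2)$ has degree at most $2N_i-2$.

Let $l$ be the lowest power of $t$ that occurs in any $P_i$, and let $\psi_i(s)$ be its coefficient. The coefficient of $t^l$ in $\Phi$ is $\psi=\sum_ie^{\beta_is}\psi_i\ne0$. It suffices to show that $\psi$ vanishes to order at most $N-1-l$.

Suppose first that at least two of the $\psi_i$ are nonzero. For these, $\deg\psi_i+1\le N_i-l/2$. So $\psi$ solves a linear differential equation of order at most $N-l$ with constant coefficients, and the claim follows.

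Suppose now that only $\psi_1$ is nonzero. Replace every $b_j^\nu$ outside the first group by one value from that group. This preserves (7.3) and reduces the number of distinct $b_j$. The new limit is
$$\tilde\Phi=e^{\beta_1s}\Big(P_1(t,s)+\sum_{i\ne1}P_i(t,0)\Big),$$
and its lowest term in $t$ is still $t^l\psi(s)$. Apply (7.4) to $\tilde\Phi(\tau t,s)$, divide by $\tau^l$ and let $\tau\to0$. It follows that $t^l\psi(s)$ has a nonzero coefficient of degree at most $N-1$.

**(b)** Write $\delta=\delta(F)$, so that $|F|_{2N-2}\lesssim\delta$ by (a). Either the $q_j$ or the $b_j$ split into two sets at a distance bounded from below.

In the first case, Theorem 2.2(b) gives $\delta(F_g)\lesssim\delta$ for both parts, and we use induction on $N$.

In the second case write $\Delta=\Delta_1+\Delta_2$, where $\Delta_2$ has at most $N/2$ atoms. Define $\tilde\Delta_2$ by replacing all $b_j$ in $\Delta_2$ by one value from $\Delta_1$. By Theorem 2.2(b), the sums belonging to $\Delta_2$ and $\tilde\Delta_2$ are $O(\delta)$ on fixed balls. Since $2(N/2)-2<N-1$, Theorem 2.2(c) yields
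$$\|\Delta_2\|_{BL}+\|\tilde\Delta_2\|_{BL}\lesssim\delta^{1/(N-1)} .$$
The measure $\Delta_1+\tilde\Delta_2$ has fewer distinct $b_j$. Its sum is $O(\delta)$ and coincides with $F$ at $s=0$. The induction hypothesis completes the proof. $\square$

### 7.4 Proof of Theorem 3.1

Write $\varepsilon=\varepsilon_n$. Let $(m_i,S_i)$ be the atoms of $G_0$ in the parametrization $(\mu,A)$, and put $\mathcal A=\operatorname{span}\{S_i\}$. We use two standard facts.

**(F1)** A compact set spanning a space of dimension $\kappa$ contains $\kappa$ elements such that each of its elements is a combination of these with coefficients in $[-1,1]$. (Choose a basis of maximal determinant.)

**(F2)** A polynomial $g\neq0$ of degree at most two in a standard Gaussian vector satisfies $P\big(|g|\le\eta(Eg^2)^{1/2}\big)\le C\eta^{1/2}$ [see Carbery and Wright (2001)].

**Step 1: construction of $U$.** Let $T=30k^2+1$ and $E_1=\mathbb R^d$. Given $E_t$, apply (F1) to the functionals $S\mapsto x^TSy$ on $\mathcal A$, where $|x|,|y|\le1$ and $y\in E_t$. Let $Y_t$ be the span of the selected vectors $y$. Define
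$$E_{t+1}=E_t\cap\Big(Y_t+\sum_{i,j}S_iS_jY_t\Big)^\perp,\qquad U=E_{T+1}^\perp+\sum_{t\le T}\sum_iS_iY_t+\operatorname{span}\{m_i\}.$$
The dimension of $U$ is bounded in terms of $k$.

Let $S\in\mathcal A$ and $\nu(S)=\|SP_{U^\perp}\|>0$. Since $U^\perp\subset E_t$, there are unit vectors $y_t\in Y_t$ with $|Sy_t|\ge\nu(S)/k$. The $y_t$ are mutually orthogonal, as are the $Sy_t$, and all these vectors lie in $U$. Thus $S|_U$ has $T$ singular values of size at least $\nu(S)/k$. Compression to a subspace of codimension $j$ is a perturbation of rank at most $2j$. Therefore
$$\nu(S)\le k\|S|_Y\|\quad\text{for all }S\in\mathcal A\text{ and all }Y\subset U\text{ of codimension at most }15k^2 .\tag{7.5}$$

**Step 2: directions outside $U$.** Let $v\perp U$ and $x$ be unit vectors. We show that there is a matrix $\Lambda=\Lambda|_U$ with $\|\Lambda\|_F\lesssim1$ such that
$$\int\big(|\mu^Tv|+|x^TAv-\operatorname{tr}(\Lambda A)|\big)\,dH\lesssim K\varepsilon,\qquad H=G,G' .\tag{7.6}$$

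Let $\mathcal S$ be the set of the at most $3k$ matrices of $G_0,G,G'$. Start with the subspace of $U$ orthogonal to all their means and to all $Sv$ and $Sx$, $S\in\mathcal S$. Take a basis $B_1,\dots,B_\kappa$ of $\mathcal A$, and do the following for $l=1,\dots,\kappa$.

1. Choose $u_l$ in the unit ball of the current subspace so as to maximize $\gamma_l=|u_l^TB_lu_l|$.
2. If $\gamma_l>0$, subtract multiples of $B_l$ from the later basis elements so that their quadratic forms vanish at $u_l$.
3. Intersect the current subspace with the orthogonal complement of $\{Su_l:S\in\mathcal S\}$.

Let $Y$ be the remaining subspace. For $S=\sum_la_lB_l$ in the final basis,
$$|a_j|\gamma_j\le|u_j^TSu_j|+\sum_{l<j}|a_l|\gamma_l .$$
Consequently
$$\|S|_Y\|\le\sum_l|a_l|\gamma_l\le2^k\max_l|u_l^TSu_l| .$$

Repeat the procedure inside $Y$ to obtain $w_1,\dots,w_\kappa$, and put $w=\sum_lw_l$. The total codimension is at most $9k+6k^2$, so (7.5) applies. For $S\in\mathcal A$ we obtain
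$$|x^TSv|\lesssim\max_l|w_l^TSw_l|,\qquad|v^TSv+w^TSw|\lesssim\max_l|u_l^TSu_l| .$$
By duality there are bounded real numbers $\lambda_l,\omega_l$ such that, on $\mathcal A$,
$$x^TSv=\sum_l\lambda_l\,w_l^TSw_l,\qquad v^TSv+w^TSw=\sum_l\omega_l\,u_l^TSu_l .$$
Define, with complex square roots,
$$\zeta=v+w+\sum_l\sqrt{-\omega_l}\;u_l,\qquad y=x-\sum_l\lambda_lw_l,\qquad\Lambda=\sum_l\lambda_lw_lw_l^T .$$

For every atom $(\mu,A)$ of the three measures, the orthogonality relations give
$$\mu^T\zeta=\mu^Tv,\qquad y^TA\zeta=x^TAv-\operatorname{tr}(\Lambda A),\qquad\zeta^TA\zeta\in\mathbb R .$$
For the atoms of $G_0$ all three quantities vanish. Hence $(F_H-F_{G_0})(ty+s\zeta)$ is a sum of at most $2k$ terms with real exponents. Agreement on $\mathcal T_1$ and Theorem 2.2(a) show that it is $O(K\sqrt{d/n})$ on fixed balls.

For $t=0$ and $t=1$ the part belonging to $G_0$ is constant in $s$, so only $k+1$ terms remain. Apply Theorem 2.2(c), with the modulus of the linear coefficient as test function. This gives
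$$\int|\mu^Tv+t\,y^TA\zeta|\,dH\lesssim K(d/n)^{1/(4k)}.$$
Finally, $(d/n)^{1/(4k)}$ is a weighted geometric mean of the two terms of $\varepsilon$, with weights $1/(2k)$ and $1-1/(2k)$. This proves (7.6).

**Step 3: construction of $V$ and $\mathcal B$.** Let $\mathcal C$ be the set of symmetric $B$ with $\|B\|_F\le1$ and $\|B\|\le\varepsilon$. By (F1) it contains at most $k$ matrices $C_l$ with the following property. For each $B\in\mathcal C$ there are $|\lambda_l|\le1$ such that $B-\sum_l\lambda_lC_l$ is orthogonal to $\mathcal A$.

Write $C_l=C_l'+C_l''$, where $C_l'$ carries the $r$ eigenvalues of largest modulus. Then $\|C_l''\|\le r^{-1/2}$. Let $V$ be the sum of the ranges of the $C_l'$, and let $\mathcal B=\operatorname{span}\{C_l''\}$.

List the atoms of $G$ and $G'$ as $(\mu_j,A_j)$, $j=1,\dots,N=2k$, allowing zero weights. For each difference $D=A_i-A_j$ take the $\lceil\varepsilon^{-2}\rceil$ eigenvectors with the largest absolute eigenvalues, and let $Y$ be the span of all these vectors. Removing these eigenvalues from $D/\|D\|_F$ leaves an element of $\mathcal C$. Pairing the resulting decomposition with $D$ gives
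$$\|D\|_F\le(k+1)\|D|_{V+Y}\|_F+\sum_l|\operatorname{tr}(C_l''D)|+|\operatorname{tr}(B_DD)|,\tag{7.7}$$
where $B_D\perp\mathcal A$, $\|B_D\|_F\le k+1$ and $\|B_D\|\le(k+1)\varepsilon$.

For $B=B_D$ we have
$$\langle(z^TBz)^2,e^{q_\theta}\rangle=(\operatorname{tr}BA+\mu^TB\mu)^2+2\operatorname{tr}(BABA)+4\mu^TBAB\mu .$$
The last two terms are $O(\varepsilon^2)$, and $\mu^TB\mu=O(\varepsilon)$. Moreover, $\operatorname{tr}BA=0$ on the atoms of $G_0$. Since $d/\sqrt n\le\varepsilon^2$, agreement on $\mathcal T_2$ yields
$$\int|\operatorname{tr}(B_DA)|\,dH\lesssim K\varepsilon,\qquad H=G,G' .\tag{7.8}$$

**Step 4: reduction to two variables.** Write $F=F_G-F_{G'}=\sum_jc_je^{q_j}$. By (F2) we can fix $u\in U$ with $|u|\lesssim1$ such that, for all $i,j$,
$$|P_U(\mu_i-\mu_j)|\lesssim|u^T(\mu_i-\mu_j)|,\qquad\|(A_i-A_j)|_U\|\lesssim|u^T(A_i-A_j)u| .\tag{7.9}$$

Let $E$ be the subspace of $V+Y$ orthogonal to all $\mu_j$ and $A_ju$. Let $x,y$ be standard Gaussian vectors in $E$ and $\xi_l$ standard Gaussian variables, all independent. Let $P_x$ project onto the part of $E$ orthogonal to all $A_jx$. Let $\Pi$ project onto the orthogonal complement of all $\mu_j$, $A_ju$, $A_jx$ and $A_jP_xy$. Define
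$$\zeta=x+iP_xy,\qquad B=\sum_l\xi_lC_l'',\qquad\tilde B=\Pi B\Pi,\qquad b_j=\tfrac12\big(\zeta^TA_j\zeta+\operatorname{tr}\tilde BA_j\big).$$
The numbers $b_j$ are real. The matrix $\tilde B-B$ has bounded rank and norm $O(|\xi|r^{-1/2})$. Its range lies in the space $Y'$ spanned by $E$, $u$, the $\mu_j$, $A_ju$, $A_jE$ and their images under $B$. This space does not depend on $x,y$, and $\dim Y'\lesssim r$ because $\varepsilon^{-2}\le r$.

We claim that, with positive probability, the $b_j$ are bounded and
$$\|D|_{V+Y}\|_F+\sum_l|\operatorname{tr}(C_l''D)|\lesssim|b_i-b_j|+\|D\|\qquad\text{for all }D=A_i-A_j,\tag{7.10}$$
$$\Big|\sum_jc_je^{q_j(tu)+b_js}\Big|_{N-1}\lesssim Kn^{-1/4}.\tag{7.11}$$
Each of the boundedly many events below has probability as close to one as we wish, if the constants are chosen suitably.

To prove (7.10), write
$$2(b_i-b_j)=x^TDx-y^TDy+\operatorname{tr}BD+\text{remainder}.$$
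The remainder has $L^2$-norm $O(\|D\|)$, because $P_x$ and $\Pi$ remove only boundedly many dimensions. The first three terms form a centered Gaussian polynomial with variance
$$4\|D|_E\|_F^2+\sum_l(\operatorname{tr}C_l''D)^2 .$$
Also $\|D|_{V+Y}\|_F\le\|D|_E\|_F+C\|D\|$. So (7.10) follows from (F2). The same calculation for $A_j$ shows that both terms of $b_j$ are bounded in $L^2$.

To prove (7.11), let $\mathcal L_B=\sum_{a,b}B_{ab}\partial_a\partial_b$. At the point $z=tu+\sigma\zeta$ we have $\Pi(\mu_j+A_jz)=0$. Hence, as formal power series,
$$\big(e^{s\mathcal L_{\tilde B}/2}F\big)(tu+\sigma\zeta)=\sum_jc_j\,e^{q_j(tu)+\sigma^2\zeta^TA_j\zeta/2}\det(I-s\tilde BA_j)^{-1/2}.\tag{7.12}$$
Suppose $|\xi|\lesssim1$. For fixed $m\ge2$,
$$|\operatorname{tr}(\tilde BA_j)^m|\le\|\tilde BA_j\|_F^m\lesssim1/r .$$
With $\sigma^2=s$, the coefficients of (7.12) of bounded degree therefore differ from those in (7.11) by $O(1/r)=O(n^{-1/4})$. It remains to bound the coefficients of the left side of (7.12).

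Let $Q$ be a homogeneous part of $\mathcal L_B^aF$, where $a$ and the degree are bounded. The function $\mathcal L_B^ae^{q_j}$ is $e^{q_j}$ times a polynomial in the quantities $(\mu_j+A_jz)^T(BA_j)^mB(\mu_j+A_jz)$ with $m<a$. Thus, for each subspace $Z$, the restriction $Q_Z=Q\circ P_Z$ belongs to $\mathcal P(Z)$ if $M$ is large enough. Moreover,
$$\|Q_Z\|_*^2=\langle(z^TBz)^aQ_Z,F\rangle .$$
Agreement on $\mathcal T_4$ and $\mathcal T_5$ now gives
$$\|Q_{U+V+Y}\|_*\lesssim Kn^{-1/4},\qquad\|Q_{Y'}\|_*\lesssim K\sqrt{rd/n}.\tag{7.13}$$

Every real polynomial $P$ of bounded degree satisfies
$$E|P(\zeta)|^2\lesssim E|P(x+iy)|^2\lesssim\|P\|_*^2 .\tag{7.14}$$
For the first inequality, note that given $x$ we set at most $N$ coordinates of $y$ to zero, and that point evaluation is bounded on a finite-dimensional space of polynomials. The second follows from the orthogonality of monomials under the complex Gaussian measure.

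Now expand the powers of $\mathcal L_{\tilde B}=\mathcal L_B+\mathcal L_{\tilde B-B}$. The terms containing only $\mathcal L_B$ are derivatives of polynomials $Q_{U+V+Y}$ in the direction $u$, evaluated at $\zeta$. Given $\xi$, they are $O(Kn^{-1/4})$ in $L^2$ by (7.13) and (7.14).

Each other term is at most $Cr^{-1/2}$ times the Euclidean norm of a derivative tensor of some $Q_{Y'}$ at $\zeta$. Apply (7.14) to each entry of this tensor and sum the squares. The resulting $L^2$-bound is
$$Cr^{-1/2}\|Q_{Y'}\|_*\lesssim K\sqrt{d/n}\le Kn^{-1/4},$$
where we used $d\le\sqrt n$. Markov's inequality proves (7.11).

**Step 5: conclusion.** Fix $b_j$ as in Step 4. Agreement on $\mathcal T_3$ gives $|F(tu)|_{2N-2}\lesssim Kn^{-1/2}$. By (7.11), Theorem 2.3(b) and Kantorovich duality, there is a coupling $(\gamma_{ij})$ of $G$ and $G'$ with
$$\sum_{i,j}\gamma_{ij}\Big(|u^T(\mu_i-\mu_j)|+|u^T(A_i-A_j)u|+|b_i-b_j|\Big)\lesssim Kn^{-1/(8k-4)}.\tag{7.15}$$

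For each pair $(i,j)$ and $D=A_i-A_j$, there are unit vectors $v,v'\perp U$ and $x$ such that
$$|\mu_i-\mu_j|\le|P_U(\mu_i-\mu_j)|+|v^T(\mu_i-\mu_j)|,\qquad\|D\|\le\|D|_U\|+2|x^TDv'| .$$
If $U=\mathbb R^d$, the last terms are absent. Combine these inequalities with (7.7), (7.9) and (7.10). Then $|\mu_i-\mu_j|+\|D\|_F$ is bounded by a constant times the bracket in (7.15) plus $h_{ij}(\theta_i)+h_{ij}(\theta_j)$. Here $h_{ij}$ is a bounded multiple of a sum of integrands from (7.6) and (7.8).

Since $\gamma_{ij}$ is at most the weight of either atom,
$$\gamma_{ij}\big(h_{ij}(\theta_i)+h_{ij}(\theta_j)\big)\lesssim K\varepsilon .$$
Summation over the at most $k^2$ pairs proves the theorem. $\square$

### 7.5 Proof of Theorem 3.2

**(a)** We may assume that $\varepsilon_n$ is smaller than a suitable constant. For $X\sim\mathcal N(\mu,\Sigma)$,
$$E\big[e^{z^TX-z^Tz/2}e^{w^TX-w^Tw/2}\big]=e^{q_\theta(z)+q_\theta(w)+z^T\Sigma w}.$$
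Hence $Eh_P(X)^2=\|\tilde P(\Sigma^{1/2}\,\cdot)\|_*^2$ with $\tilde P=e^{q_\theta(\partial)}P$. For bounded degrees it follows that
$$Eh_P(X_1)^2\le CR^C\|P\|_*^2\qquad\text{on }\mathcal G_k(R).\tag{7.16}$$
Replacing $F_G(z)$ by $F_G(z/R)$ moves the parameters into the set of Theorem 3.1. It preserves the form of (2.1) and (7.16), and it changes $W$ by a factor of at most $R^2$.

Each class $\mathcal T_i$ is a bounded union of families whose coefficients are polynomials of bounded degree in $O(\pi_i)$ real parameters. Indeed, a free subspace $Y$ requires $d\dim Y$ parameters, and the forms on a subspace $Z$ require $O((\dim Z)^2)$. For $\mathcal T_4$ we use $\varepsilon_n^{-2}\le\min(r,\sqrt n/d)$.

We estimate the moments (2.1) by medians of means, following the VC argument of Depersin (2020). Divide a sample of size of order $n$ into $J=C_1\pi_i$ equal blocks. Call a block bad for $P$ if its average of $h_P$ deviates from the mean by more than $CR^C\sqrt{J/n}\,\|P\|_*$. By (7.16), this has probability at most $1/10$.

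Badness is decided by the sign of a polynomial of bounded degree in the parameters of $P$. By Warren (1968), $m\ge p$ such polynomials in $p$ variables have at most $(Cm/p)^p$ sign patterns. The events therefore form a VC class of dimension $O(\pi_i)$. If $C_1$ is large, then with probability at least $1-\alpha/5$ fewer than half of the blocks are bad, simultaneously for all $P\in\mathcal T_i$. On this event all medians have error at most $CR^C\sqrt{\pi_i/n}\,\|P\|_*$.

Use half of the data for $\mathcal T_1,\mathcal T_2$, and choose any $G_0$ whose moments match the medians within twice these tolerances. Construct $U,V,\mathcal B$ from $G_0$, and use the other half for $\mathcal T_3,\mathcal T_4,\mathcal T_5$. Let $\hat G$ be any distribution in the model that matches all five sets of medians in the same sense. Both searches may be restricted to a countable dense set. With probability at least $1-\alpha$ they succeed, and Theorem 3.1 applies to $G_0,G,\hat G$ with $K=CR^C$.

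**(b)** We construct two families of mixtures.

*The term $(d^2/n)^{1/4}$.* For $\|B\|_F=1$ and small $\tau$, let
$$P_B=\tfrac12\mathcal N(0,I+\tau B)+\tfrac12\mathcal N(0,I-\tau B).$$
Then
$$\chi^2\big(P_B\,\|\,\mathcal N(0,I)\big)=\tfrac12\det(I-\tau^2B^2)^{-1/2}+\tfrac12\det(I+\tau^2B^2)^{-1/2}-1\lesssim\tau^4 .$$
If $d$ exceeds an absolute constant, there are $e^{cd^2}$ such matrices with $\|B\pm B'\|_F\ge1/2$ for all pairs. Fano's inequality with $\tau=c\min\{(d^2/n)^{1/4},1\}$ gives the claim. For bounded $d$ this term is dominated by the other one.

*The term $n^{-1/(8k-4)}$.* The rate for fixed $d$ is that of Zhang (2026). We give a construction to keep control of the weights. For $N=2,\dots,2k$ we build a sum $F=\sum_{j\le N}c_je^{a_jt+b_jt^2/2}$, with distinct exponents and nonzero weights, that vanishes to order $2N-2$. Start with $e^{t^2/2}-1$.

Given $F$, let $x$ be a zero of the Hermite polynomial $\mathrm{He}_{2N-1}$, and add the term
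$$c\lambda^{2-2N}\exp\{(\lambda x+a)t-\lambda^2t^2/2\}.$$
Its $m$th derivative at zero is $c\lambda^{m+2-2N}\mathrm{He}_m(x+a/\lambda)$. Choose $c$ and $a$ such that
$$c\,\mathrm{He}_{2N-2}(x)=-F^{(2N-2)}(0),\qquad ca\,\mathrm{He}_{2N-1}'(x)=-F^{(2N-1)}(0).$$
By Theorem 2.1, $c\ne0$. As $\lambda\to\infty$, the first $2N$ Taylor coefficients of the new sum tend to zero.

The Jacobian of these coefficients with respect to $(c_j,a_j)_{j\le N}$ is invertible. Otherwise a nontrivial sum $\sum_j(\alpha_j+\beta_jt)e^{q_j}$ would vanish to order $2N$, contrary to Theorem 2.1. A small change of these parameters therefore makes all $2N$ coefficients vanish.

The sign of $\mathrm{He}_{2N-2}$ alternates along the zeros of $\mathrm{He}_{2N-1}$, so the sign of $c$ can be prescribed. For $N\ge3$ this is possible with $x\ne0$. We thus obtain a sum $F$ with $k$ positive and $k$ negative weights that vanishes to order $4k-2$, and in which $a_{2k}$ differs from all other $a_j$.

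Normalize the positive and the negative part to probability measures. Assign to the $j$th atom the distribution $\mathcal N(\tau a_j,1+\tau^2b_j)$ in the first coordinate and standard normal distributions in the others. The resulting univariate densities $f_\tau,f_\tau'$ have a difference whose Fourier transform is proportional to $e^{-t^2/2}F(i\tau t)$. For small $\tau$, Taylor's formula gives
$$|f_\tau-f_\tau'|\lesssim\tau^{4k-2}e^{-2x^2/5},\qquad f_\tau'\gtrsim e^{-3x^2/5}.$$
The $\chi^2$-divergence is therefore $O(\tau^{8k-4})$, while the mixing distributions are at distance at least $c\tau$. Le Cam's method with $\tau=cn^{-1/(8k-4)}$ proves the claim.

In both families the weights are bounded below in terms of $k$. The statement for $W_{\rm TV}$ follows from the bounds of Devroye, Mehrabian and Reddad (2018). For Gaussians near $\mathcal N(0,I)$ that are univariate or have a common mean, they show that the total variation distance is at least a constant times $|\mu-\mu'|+\|\Sigma-\Sigma'\|_F$. $\square$

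### 7.6 Proof of Theorem 4.1

The lower bound is Theorem 3.2(b). For the upper bound, constants may depend on $w$, and $n$ is assumed to be large. We use independent subsamples of size of order $n$ for Step 1 and for each index $i$ in Steps 2 and 3.

**Step 1: reference distributions.** Ashtiani et al. (2020) proved that a mixture of $k$ Gaussians can be estimated within $\eta$ in total variation, with any fixed confidence, from $\eta^{-2}kd^2\,\mathrm{polylog}(kd/\eta)$ observations. By projection, the estimate may be taken to be such a mixture. Apply this with $\eta=w/2$, and let $\gamma_l=\mathcal N(m_l,S_l)$ be the at most $k$ nonsingular components of the estimate.

If $f_j$ is the density of a true component and $\hat f$ that of the estimate, then $\int\min(wf_j,\hat f)\ge w/2$. Thus $f_j$ has affinity $\int\sqrt{f_j\gamma_l}\ge w/(2k)$ with some $\gamma_l$. We call a Gaussian *near* $\gamma_l$ if this affinity is at least $w/(4k)$.

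If $\lambda_a$ are the eigenvalues of $S_l^{-1}\Sigma$, the negative logarithm of the affinity of $\mathcal N(\mu,\Sigma)$ and $\gamma_l$ is
$$\tfrac14(\mu-m_l)^T(\Sigma+S_l)^{-1}(\mu-m_l)+\tfrac12\sum_a\log\frac{1+\lambda_a}{2\sqrt{\lambda_a}} .$$
Nearness therefore implies
$$cS_l\preceq\Sigma\preceq CS_l,\qquad\|S_l^{-1/2}\Sigma S_l^{-1/2}-I\|_F+|S_l^{-1/2}(\mu-m_l)|\le C.\tag{7.17}$$
By a Gaussian integration, the likelihood ratio of such a distribution with respect to $\gamma_l$ has a bounded moment of some order greater than one. Hölder's inequality then gives
$$E_{\mu,\Sigma}\,\omega\le C(E_{\gamma_l}\omega)^c\qquad\text{for all functions }0\le\omega\le1.\tag{7.18}$$

**Step 2: a Gaussian weight.** Fix $i$ and choose affine coordinates in which $\gamma_i=\mathcal N(0,I)$. Let $L=\lceil C_1\log n\rceil$. Let $E_l$ be spanned by the $\min(L,d)$ leading eigenvectors of $S_l$, and put
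$$Q=\frac1{kL}\sum_lP_{E_l},\qquad\omega(x)=e^{-x^TQx/2}.$$
Then $\operatorname{tr}Q\le1$ and $\|Q\|_F\le L^{-1/2}$. Multiplication by $\omega$ turns $\mathcal N(\mu,\Sigma)$ into $a\,\mathcal N(\tilde\mu,T)$, where
$$T=(\Sigma^{-1}+Q)^{-1},\qquad\tilde\mu=T\Sigma^{-1}\mu,$$
$$a=\det(I+Q\Sigma)^{-1/2}\exp\Big\{-\tfrac12|\Sigma^{-1/2}(\mu-\tilde\mu)|^2-\tfrac12\tilde\mu^TQ\tilde\mu\Big\}.$$
We call $(\tilde\mu,T)$ the *image* of $(\mu,\Sigma)$, and write $a_l$ and $(\tilde m_l,T_l)$ for the quantities belonging to $\gamma_l$.

Call $l$ *negligible* if $a_l\le e^{-L/2}$. By (7.18), components near such a $\gamma_l$ have $a\le n^{-2}$ when $C_1$ is large.

If $l$ is not negligible, then $\det(I+QS_l)<e^L$. For $d>L$ the $L$th largest eigenvalue of $S_l$ is therefore at most $2kL$, and in all cases $T_l\preceq2kL\,I$. Also $|S_l^{-1/2}(m_l-\tilde m_l)|^2\le L$. For a component near $\gamma_l$ we use (7.17) and the identities
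$$T-T_l=T(S_l^{-1}-\Sigma^{-1})T_l,$$
$$\tilde\mu-\tilde m_l=T\big[\Sigma^{-1}(\mu-m_l)+(\Sigma^{-1}-S_l^{-1})(m_l-\tilde m_l)\big].$$
Since $\|TS_l^{-1/2}\|+\|T_lS_l^{-1/2}\|\lesssim\sqrt L$, they give
$$\|T\|\lesssim L,\qquad|\tilde\mu-\tilde m_l|+\|T-T_l\|_F\lesssim L.\tag{7.19}$$

**Step 3: removal of distant components.** For non-negligible $l$ let $e_l=|\tilde m_l|+\|T_l-I\|_F$. Among the numbers $\rho=L^{2\cdot5^j}$, $j=0,\dots,k$, there is one such that no $e_l$ lies in $(\rho,\rho^5]$. Call $l$ *inner* if $e_l\le\rho$ and *outer* if $e_l>\rho^5$. For outer $l$ define
$$\Omega_l=\begin{cases}\{x:\ |x^T\tilde m_l|\le\rho^2|\tilde m_l|/2\}&\text{if }|\tilde m_l|\ge\rho^2,\\[1mm]\{x:\ |x^TB_lx-\operatorname{tr}B_l|\le\rho^5/4\}&\text{otherwise,}\end{cases}$$
where $B_l=(T_l-I)/\|T_l-I\|_F$.

We compare the images of components near an inner reference with those of components near $\gamma_l$, using (7.19).

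- In the first case the statistic $x^T\tilde m_l/|\tilde m_l|$ has mean $O(\rho)$ or at least $\rho^2-O(L)$, respectively. Its standard deviation is $O(\sqrt L)$.
- In the second case the quadratic statistic has mean $O(\rho^2)$ or at least $\rho^5/2-O(\rho^4)$, respectively. Its standard deviation is $O(\rho^{5/2})$.

Gaussian polynomials of degree at most two have exponential tails. Hence $\Omega_l$ has probability at least $1-n^{-2}$ under the former images and at most $n^{-2}$ under the latter.

Accept an observation $x$ with probability $\omega(x)$ if it lies in all the sets $\Omega_l$, and reject it otherwise. Up to $O(n^{-2})$ in total variation, the subprobability law of an accepted observation is the Gaussian mixture with mixing measure
$$\Gamma_i=\sum_jp_ja_j\,\delta_{(\tilde\mu_j,T_j)} .$$
Here the sum runs over the true components that are near an inner reference. Their images satisfy the bounds of $\mathcal G_k(2\rho)$.

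A true component near $\gamma_i$ has $a\ge c$ and a bounded image. It cannot be near a negligible or an outer reference, so it is included in $\Gamma_i$. If such a component exists, the acceptance probability is at least a constant $c_0>0$.

If the acceptance frequency is below $c_0/2$, put $\hat\Gamma_i=0$. Otherwise apply Theorem 3.2(a) with $R=2\rho$ and $\alpha=1/(20k)$ to the accepted observations. Multiply the result by the acceptance frequency to obtain $\hat\Gamma_i$. Except with probability $1/(10k)$, one of the following holds:

- $\hat\Gamma_i=0$ and no true component is near $\gamma_i$; or
- $\int\psi\,d(\hat\Gamma_i-\Gamma_i)=O(L^C\varepsilon_n)$, uniformly over functions $\psi$ that are bounded and Lipschitz for the distance used in $W$.

**Step 4: combination.** For a Gaussian $\theta$ let $h_i(\theta)$ be the positive part of its affinity with $\gamma_i$ minus $w/(4k)$, and put
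$$\chi_i=\frac{h_i}{\max\{\sum_lh_l,\ w/(4k)\}} .$$
These functions are Lipschitz in the Hellinger distance. The function $\chi_i$ vanishes unless $\theta$ is near $\gamma_i$, and $\sum_i\chi_i=1$ at every true component.

Let $\phi$ have values in $[0,1]$ and be 1-Lipschitz for total variation. Define $\psi_i=\phi\chi_i/a$ as a function of the image $(\tilde\mu,T)$, and extend it by zero. By (7.17), its support lies in a set
$$\{|\tilde\mu|\le C,\ \|T-I\|_F\le C,\ T\succeq I/C\}.$$
Consider the same set with $2C$ in place of $C$. There the inverse map $\Sigma=(T^{-1}-Q)^{-1}$, $\mu=\Sigma T^{-1}\tilde\mu$ is well defined and Lipschitz, because $\|Q\|_F\le L^{-1/2}$. The function $1/a$ is bounded and Lipschitz, because $\operatorname{tr}Q\le1$. By the affinity formula, the Hellinger distance is at most a constant times the parameter distance. Hence $\psi_i$ is bounded and Lipschitz, uniformly in $\phi$ and $d$.

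Since $\int\phi\chi_i\,dG=\int\psi_i\,d\Gamma_i$, with probability at least $2/3$ we have
$$\sup_\phi\Big|\int\phi\,dG-\sum_i\int\psi_i\,d\hat\Gamma_i\Big|\lesssim L^C\varepsilon_n .$$
Let $\hat G\in\mathcal G_{k,w}$ minimize the left side, with $\hat G$ in place of $G$, up to $1/n$. Kantorovich duality gives
$$W_{\rm TV}(\hat G,G)\lesssim\varepsilon_n\log^Cn .$$
This is at most $\varepsilon$ for the sample size stated in the theorem. $\square$
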